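\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[left=2.2cm,top=2.4cm,right=2.2cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\En}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dima}{dim_A}

\begin{document}

\title[Hardy--Sobolev inequalities in arbitrary open sets]
{Truncated Riesz potentials and\\ Hardy--Sobolev-type inequalities in arbitrary open sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

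\begin{abstract}
Let $\Omega$ be any open subset of $\R^n$, or of an unbounded complete doubling metric space supporting a Poincar\'e inequality, and let $1<p<\infty$. We show that every inequality $\|u\|_{L^q(\sigma)}\le N\|\nabla u\|_{p}$ for functions supported in $\Omega$ is equivalent to a norm inequality for a Riesz potential, truncated at the radius where the Wiener integral of the complement reaches the value one. We deduce characterizations of the admissible measures $\sigma$ by conditions on balls and cubes, for all $0<q<\infty$. This extends the theorems of Adams, Kerman--Sawyer, Hedberg--Wolff and Cascante--Ortega--Verbitsky from the whole space to all open sets, with constants independent of the set. We also give a two-sided formula for the capacity of an arbitrary condenser. All results hold for fractional energies as well.
\end{abstract}

\maketitle

\section{Introduction}

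The inequalities of Hardy and Sobolev, and the Hardy--Sobolev inequalities between them, are special cases of the inequality
\begin{equation}\label{e.main}
\biggl(\int_\Omega |u|^q\,d\sigma\biggr)^{1/q}\le N\biggl(\int_\Omega|\nabla u|^p\,dx\biggr)^{1/p},
\qquad u\in C_0^\infty(\Omega).
\end{equation}
Here $\Omega\subset\R^n$ is open, $\sigma$ is a Borel measure on $\Omega$, $1<p<\infty$ and $0<q<\infty$. For $q\ge p$, Maz'ya proved that \eqref{e.main} holds if and only if $\sigma(K)^{p/q}\le C\capa(K,\Omega)$ for every compact $K\subset\Omega$, where $\capa$ is the variational $p$-capacity; see \cite{Maz}. To use this criterion one has to know the capacity, relative to $\Omega$, of every compact set. Much more explicit answers exist when $\Omega=\R^n$ and $p<n$, because then \eqref{e.main} is equivalent to a norm inequality for the Riesz potential. They are due to Adams \cite{Ad} for $q>p$, to Kerman and Sawyer \cite{KS} for $q=p$, and to Cascante, Ortega and Verbitsky \cite{COV} for $q<p$. The case $q=1$ is Wolff's inequality \cite{HW}.

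Dyda, Ihnatsyeva, Lehrb\"ack, Tuominen and V\"ah\"akangas \cite{DILTV} combined Riesz potentials with Muckenhoupt weights to prove Hardy--Sobolev inequalities, in which $\sigma$ is a power of the distance $\delta_E=\dist(\cdot,E)$ to the set $E=\R^n\setminus\Omega$. As they explain, their method reaches only ``thin'' sets $E$, for which it does not matter that $u$ vanishes on $E$; further limits of the method are discussed in \cite{PU}. ``Thick'' sets are treated by other means \cite{Lew,LV}, and so are certain mixtures of the two types \cite{Leh}. This leaves two problems.
\begin{itemize}
\item[(i)] Find an operator that does for an arbitrary open set what the Riesz potential does for $\R^n$.
\item[(ii)] Decide the validity of \eqref{e.main} by testing on balls or cubes, with no assumption on $\Omega$.
\end{itemize}

We solve both problems. For a closed set $F\subset\R^n$, let
\[
\Theta_F(x,r)=\biggl(\frac{\capa(F\cap\overline B(x,r),B(x,2r))}{r^{n-p}}\biggr)^{1/(p-1)}
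\]
be the integrand of the Wiener criterion. We define the \emph{Wiener distance} from $x\in\Omega$ to $E$ by
\[
\varrho(x)=\sup\biggl\{r>0:\int_0^r\Theta_E(x,t)\,\frac{dt}t\le 1\biggr\}\in[\delta_E(x),\infty].
\]
If $E$ has zero capacity, then $\varrho=\infty$. If $E$ is uniformly fat, then $\varrho$ is comparable to $\delta_E$. In $\R^n$ our answer to (i) is the following.

\begin{thm}\label{t.intro1}
Let $\Omega\subset\R^n$ be any open set, let $1<p<\infty$ and $0<q<\infty$. Then \eqref{e.main} holds if and only if the truncated Riesz potential
\[
f\mapsto\int_{|x-y|<\varrho(x)}\frac{f(y)}{|x-y|^{n-1}}\,dy
\]
is bounded from $L^p(\R^n)$ to $L^q(\sigma)$. Its norm is comparable to the best constant in \eqref{e.main}, with factors depending only on $n$ and $p$.
\end{thm}

To answer (ii), let $\sigma_r$ be the restriction of $\sigma$ to the set $\{\varrho\ge r\}$. The classical conditions remain necessary and sufficient in every open set, provided that at each scale one measures with $\sigma_r$ in place of $\sigma$.

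\begin{thm}\label{t.intro2}
Let $\Omega\subset\R^n$ be any open set and let $1<p<n$. Below $Q$ and $R$ denote dyadic cubes. Inequality \eqref{e.main} holds if and only if
\begin{itemize}
\item[(A)] in the case $q>p$: \ $\sigma_r(B(x,r))\le Cr^{(n-p)q/p}$ for all $x\in\R^n$ and $r>0$;
\item[(B)] in the case $q=p$: \ for all $Q$ and all $r\ge\ell(Q)$,
\[
\sum_{R\subset Q}\biggl(\frac{\sigma_r(R)}{\ell(R)^{n-p}}\biggr)^{1/(p-1)}\sigma_r(R)\le C\sigma_r(Q)<\infty\,;
\]
\item[(C)] in the case $q<p$: \ the following function of $x$ belongs to $L^{q(p-1)/(p-q)}(\sigma)$:
\[
\sum_{R\ni x,\ \ell(R)\le\varrho(x)}\biggl(\frac{\sigma_{\ell(R)}(R)}{\ell(R)^{n-p}}\biggr)^{1/(p-1)}.
\]
\end{itemize}
\end{thm}

The set $\Omega$ enters only through the function $\varrho$, which does not depend on $\sigma$ or $q$. Some capacitary information on $E$ is unavoidable: already for the Lebesgue measure and $q=p$, the answer is given by the capacitary inradius of $\Omega$, see \cite{Maz}. As far as we know, the results are new even for $p=2$. For instance, the Green function of an arbitrary open set $\Omega\subset\R^n$, $n\ge3$, satisfies
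\begin{equation}\label{e.green}
\iint G_\Omega(x,y)\,d\sigma(x)\,d\sigma(y)\simeq
\iint_{|x-y|<\min\{\varrho(x),\varrho(y)\}}\frac{d\sigma(x)\,d\sigma(y)}{|x-y|^{n-2}}
\end{equation}
for all Radon measures $\sigma$ on $\Omega$, with constants depending only on $n$.

The same method computes the capacities in Maz'ya's criterion. The capacity of any condenser is determined, up to constants, by the capacity densities of its two plates taken separately.

\begin{thm}\label{t.intro3}
Let $1<p<\infty$, let $\Omega\subset\R^n$ be open and let $K\subset\Omega$ be compact. Then, with constants depending only on $n$ and $p$,
\[
\capa(K,\Omega)\simeq\capa(K,\R^n)+\int_0^\infty\!\!\int_{\R^n}\min\{\Theta_K(x,r),\Theta_E(x,r)\}^p\,\frac{dx\,dr}{r^{p+1}}\,.
\]
\end{thm}

We prove all three theorems in metric measure spaces, for all $1<p<\infty$, and for first order and fractional energies at the same time. In particular, the Lebesgue measure in \eqref{e.main} may be replaced by any $A_p$-weight. Section~\ref{s.prelim} describes the setting, and Section~\ref{s.dyadic} contains the estimates for capacity densities. The general forms of Theorems~\ref{t.intro1}, \ref{t.intro2} and~\ref{t.intro3} are proved in Sections~\ref{s.riesz}, \ref{s.weights} and~\ref{s.condenser}, respectively. For distance weights and $q>p$, Corollary~\ref{c.distance} gives one necessary and sufficient condition that covers thin, thick and mixed complements.

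Let us comment on the closest earlier work. If $\Omega$ satisfies Hardy's inequality, then capacity is quasiadditive over a Whitney cover, and this reduces \eqref{e.main} to local inequalities; see Aikawa \cite{Aik} and Lehrb\"ack and Shanmugalingam \cite{LS}. This corresponds to truncating at $\delta_E$. It cannot work in general, since quasiadditivity is essentially equivalent to Hardy's inequality \cite{LS}. For $p=2$ there are testing criteria in terms of the Green function, in domains where this function can be modified to a quasi-metric kernel; see e.g.\ \cite{FNV}. In arbitrary open sets, Hardy inequalities for particular weights built from capacity densities were obtained recently in response to a question of Maz'ya \cite[Problem~8]{Maz75}; see Chen, Frank, Xiao, Yang, Yuan and Zhang \cite{CFX}, the references there, and Hara \cite{Hara}. Our Proposition~\ref{p.hardy} is a dyadic estimate of this type, and the same power of the capacity density occurs in \cite{Hara}. What we add is the characterization of all weights, and the formula for condensers.

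Several of our tools are known in other forms. Dyadic potentials and their smooth versions go back to Hedberg and Wolff \cite{HW}; see \cite{AH}, also for Netrusov's related arguments. Capacities and Hardy inequalities on trees, including versions of Lemmas~\ref{l.rec} and~\ref{l.compare}, are found in \cite{ARS,ARSW}. The truncation argument is Maz'ya's. We include proofs of the forms that we need.

The method has limits. It does not cover $p=1$, and the measure on the gradient side must be doubling and support a Poincar\'e inequality. On the other hand, it requires nothing of $\Omega$ or $\sigma$.

\section{Preliminaries on metric spaces}\label{s.prelim}

Let $X=(X,d,\mu)$ be a complete metric space with a doubling Borel measure, that is,
\[
0<\mu(B(x,2r))\le C_D\,\mu(B(x,r))<\infty
\]
for all open balls. We write $\overline B(x,r)=\{y:d(x,y)\le r\}$, and $u_F=\fint_Fu\,d\mu$ is the average of $u$ over $F$. The non-centered maximal operator is denoted by $\mathcal M$. We fix $1<p<\infty$ and $0<s\le1$, set $p'=p/(p-1)$, and assume the following.
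\begin{itemize}
\item[(S1)] $B(x,2r)\setminus B(x,r)\ne\emptyset$ for all $x\in X$ and $r>0$.
\item[(S2)] If $s=1$, then $X$ supports a $(1,p)$-Poincar\'e inequality: there is $C_P\ge1$ such that
\[
\fint_{B(x,r)}|u-u_{B(x,r)}|\,d\mu\le C_Pr\biggl(\fint_{B(x,C_Pr)}g^p\,d\mu\biggr)^{1/p}
\]
whenever $g$ is an upper gradient of a locally integrable function $u$.
\end{itemize}
We refer to \cite{BB} for these notions. Closed bounded sets are compact. By (S1) and doubling, $X$ is unbounded and the reverse doubling estimate $\mu(B(x,\eps r))\le C\eps^\eta\mu(B(x,r))$ holds for $0<\eps<1$ with some $\eta>0$. By the theorem of Keith and Zhong \cite{KZ}, the inequality in (S2) also holds with some exponent $1\le p_0<p$ in place of $p$, with different constants.

The Lipschitz functions on $X$ with compact support in an open set $\Omega$ form the class $\Lip_c(\Omega)$. The \emph{energy} of $u\in\Lip_c(X)$ is
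\[
\En(u)=\inf_g\int_Xg^p\,d\mu\quad(s=1),\qquad
\En(u)=\int_X\int_X\frac{|u(y)-u(z)|^p\,d\mu(z)\,d\mu(y)}{d(y,z)^{sp}\mu(B(y,d(y,z)))}\quad(s<1),
\]
where the infimum is over the upper gradients of $u$. For compact $K\subset\Omega$ we set
\[
\capa(K,\Omega)=\inf\{\En(u):u\in\Lip_c(\Omega),\ u\ge1\text{ on }K\}.
\]
The assumptions hold in $\R^n$ with $d\mu=w\,dx$, $w\in A_p$. There $\En(u)=\int|\nabla u|^pw\,dx$ when $s=1$, and by mollification $\Lip_c(\Omega)$ may be replaced with $C_0^\infty(\Omega)$ in our inequalities.

In both cases $\En^{1/p}$ is a norm on $\Lip_c(X)$. It does not increase under composition with $1$-Lipschitz functions fixing the origin, and $\En(\max\{u,v\})\le\En(u)+\En(v)$. The truncations $u^{[i]}=\min\{(2^{-i}|u|-1)_+,1\}$ equal $1$ where $|u|\ge2^{i+1}$, and they satisfy
\begin{equation}\label{e.trunc}
\sum_{i\in\Z}2^{ip}\,\En(u^{[i]})\le2\,\En(u).
\end{equation}
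For $s<1$ this holds pointwise for the integrands. For $s=1$ it holds since $2^{-i}g\one_{\{2^i\le|u|\le2^{i+1}\}}$ is an upper gradient of $u^{[i]}$.

A \emph{dyadic system} $\D=\bigcup_{j\in\Z}\D_j$, with parameters $0<\gamma\le\frac12$ and $\Lambda\ge1$, consists of Borel partitions $\D_j$ of $X$ such that $\D_{j+1}$ refines $\D_j$ and each cube $Q\in\D_j$ satisfies
\[
B(x_Q,\ell(Q)/\Lambda)\subset Q\subset B_Q:=B(x_Q,\Lambda\ell(Q)),\qquad\ell(Q):=\gamma^j.
\]
By Hyt\"onen and Kairema \cite[Theorem~4.1]{HK}, for suitable $\gamma$ and $\Lambda$ there are finitely many \emph{adjacent} dyadic systems such that every ball $\overline B(x,r)$ lies in a cube $Q$ of one of them, with $r\le\ell(Q)\le\Lambda r$. Until Section~\ref{s.condenser} we work with one arbitrary dyadic system. In $\R^n$ it may be the usual one.

We regard cubes of different generations as distinct, and $R\subset Q$ means that $R$ is $Q$ or a descendant of $Q$. The parent of $R$ is $\widehat R$. If $R\subset Q$, then $kB_R\subset kB_Q$ for all $k\ge2$. Two cubes of the same generation are \emph{neighbors}, $Q\sim Q'$, if $2B_Q\cap2B_{Q'}\ne\emptyset$. In this case $Q'\subset5B_Q$, and the parents are neighbors too. A cube has boundedly many children and neighbors, and the numbers
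\[
c_Q=\mu(Q)\ell(Q)^{-sp}
\]
of all these cubes are comparable. A \emph{sequence} is a function $a\colon\D\to[0,\infty)$, and we write
\[
\|a\|=\Bigl(\sum_{R\in\D}a_R^p\,c_R\Bigr)^{1/p},\qquad I_Qa=\sum_{R\subset Q}a_R\one_R .
\]
Constants $C,c>0$, and those implicit in $\simeq$, depend only on $p,s,C_D,C_P,\gamma,\Lambda$, unless stated otherwise.

The next three lemmas let us pass between functions and sequences.

\begin{lem}\label{l.stop}
Let $0\le G\in L^p(\mu)$ and $b_Q=\ell(Q)^s\inf_QG$. There is a sequence $a$ with $\|a\|\le C\|G\|_p$ such that
\[
\sum_{P\subset R\subset Q}b_R\le Cb_Q+\sum_{P\subset R\subset Q}a_R\qquad\text{whenever }P\subset Q.
\]
Moreover, $\sum_{Q:\,b_Q\ge\eps}c_Q\le C\eps^{-p}\|G\|_p^p$ for all $\eps>0$.
\end{lem}

\begin{proof}
Write $G_R=\inf_RG$. Call $R$ principal if $G_{\widehat R}\le2^i<G_R$ for some $i\in\Z$. For the largest such $i$ we have $G_R\le2^{i+1}$. For fixed $i$, the cubes with $G_{\widehat R}\le2^i<G_R$ are disjoint subsets of $\{G>2^i\}$. Hence
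\[
\sum_{R\text{ principal}}b_R^pc_R\le\sum_i2^{(i+1)p}\mu(\{G>2^i\})\le C\|G\|_p^p.
\]
Cut the chain of cubes from $Q$ down to $P$ just before each principal cube. Along each piece $G_R$ grows at most by the factor $2$, while $\ell(R)^s$ decreases geometrically. The sum of $b_R$ over a piece is therefore at most $C$ times its first term. So we can take $a_R=Cb_R$ for principal cubes and $a_R=0$ otherwise.

If $x\in Q$ and $b_Q\ge\eps$, then $\ell(Q)^{-s}\le G(x)/\eps$. Thus $\sum_{b_Q\ge\eps}\ell(Q)^{-sp}\one_Q\le C\eps^{-p}G^p$, and integration gives the last claim.
\end{proof}

\begin{lem}\label{l.down}
For each $u\in\Lip_c(X)$ there is a sequence $a$, vanishing on all sufficiently small cubes, such that $\|a\|^p\le C\En(u)$ and
\begin{itemize}
\item[(A)] $I_Qa(x)\ge1$ if $x\in Q$ and $|u(x)-u_Q|\ge\frac14$;
\item[(B)] $a_Q\ge1$ if $|u_Q-u_{Q'}|\ge\frac14$ for some $Q'\sim Q$.
\end{itemize}
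\end{lem}

\begin{proof}
Let $o_Q=\fint_{5B_Q}|u-u_{5B_Q}|\,d\mu$. Then $|u_Q-u_{Q'}|\le Co_Q$ for all children and neighbors $Q'$ of $Q$. Choose $J$ so that the oscillation of $u$ on $5B_R$ is less than $\frac18$ for all $R$ of generation at least $J$. In both (A) and (B) the cube $Q$ has generation less than $J$. In case (A) we have $\sum_{P\subset R\subset Q}o_R\ge c$, where $x\in P\in\D_J$, and in case (B) we have $o_Q\ge c$. We set $a=0$ on generations greater than $J$, and define it on the others as follows.

Let first $s<1$. Given $y\ne z$, each generation has boundedly many cubes with $y,z\in5B_Q$, and these satisfy $\ell(Q)\ge c\,d(y,z)$ and $\mu(Q)\ge c\mu(B(y,d(y,z)))$. Hence
\[
\sum_Qo_Q^pc_Q\le C\sum_Q\frac1{\ell(Q)^{sp}\mu(Q)}\int_{5B_Q}\int_{5B_Q}|u(y)-u(z)|^p\,d\mu(z)\,d\mu(y)\le C\En(u),
\]
and we take $a_Q=Co_Q$.

Let then $s=1$. Choose an upper gradient $g$ with $\int g^p\,d\mu\le2\En(u)$ and put $G=(\mathcal Mg^{p_0})^{1/p_0}$. Then $\|G\|_p^p\le C\En(u)$, and $o_Q\le Cb_Q$ by the Poincar\'e inequality, with $b_Q$ as in Lemma~\ref{l.stop}. Let $a'$ be the sequence from that lemma. Then $a=Ca'+\one_{\{b\ge\eps\}}$ works for a sufficiently small constant $\eps$.
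\end{proof}

\begin{lem}\label{l.up}
Let $a$ be a finitely supported sequence and $Q\in\D$. There is $U\in\Lip_c(X)$ with
\[
I_Qa\le U\le C\sum_{R\subset Q}a_R\one_{2B_R}\qquad\text{and}\qquad\En(U)\le C\|a\|^p.
\]
\end{lem}

\begin{proof}
We may assume that $a$ is supported on the subcubes of $Q$. Choose $\ell(R)^{-1}$-Lipschitz functions $\varphi_R$ with $\one_R\le\varphi_R\le\one_{2B_R}$.

Let first $s<1$. Put $U=\sum_jU_j$, where $U_j=\sum_{R\in\D_j}a_R\varphi_R$, and write
\[
\omega_i(v)=\biggl(\int_X\fint_{B(y,\gamma^i)}|v(y)-v(z)|^p\,d\mu(z)\,d\mu(y)\biggr)^{1/p}.
\]
Doubling gives $\En(U)\le C\sum_i\gamma^{-isp}\omega_i(U)^p$. The balls $3B_R$, $R\in\D_j$, have bounded overlap, so $\omega_i(U_j)\le C\min\{1,\gamma^{i-j}\}\gamma^{js}\|a\one_{\D_j}\|$. Therefore
\[
\gamma^{-is}\omega_i(U)\le C\sum_j\min\{\gamma^{(j-i)s},\gamma^{(i-j)(1-s)}\}\,\|a\one_{\D_j}\|,
\]
and the claim follows from Young's convolution inequality.

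Let then $s=1$, and write $\alpha_R=a_R/\ell(R)$. Going down from $Q$, we keep a cube $R$ if $\alpha_R>0$ and $\alpha_R\ge2\alpha_P$ for every kept cube $P\supsetneq R$. Sums over kept cubes are denoted by $\sum'$. If $a_R>0$ and $R$ is not kept, then $a_R\le2a_P\ell(R)/\ell(P)$ for the nearest kept ancestor $P$. Hence $I_Qa\le C\sum'a_R\varphi_R=:U$. The function $C\sum'\alpha_R\one_{3B_R}$ is an upper gradient of $U$. For $h\ge0$ we have $\int_{3B_R}h\,d\mu\le C\int_R\mathcal Mh\,d\mu$, and so by duality
\[
\En(U)\le C\int_X\Bigl(\sum\nolimits'\alpha_R\one_R\Bigr)^p\,d\mu\le C\sum\nolimits'\alpha_R^p\mu(R)\le C\|a\|^p.
\]
The second step holds because the numbers $\alpha_R$ grow geometrically along nested kept cubes.
\end{proof}

\section{Capacity densities and dyadic capacities}\label{s.dyadic}

For a closed set $F\subset X$ we write
\[
c(x,r)=\frac{\mu(B(x,r))}{r^{sp}},\qquad
\Theta_F(x,r)=\biggl(\frac{\capa(F\cap\overline B(x,r),B(x,2r))}{c(x,r)}\biggr)^{1/(p-1)}.
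\]
The capacity here is upper semicontinuous in $(x,r)$, so $\Theta_F$ is a Borel function. It has a discrete counterpart that obeys an exact recursion.

\begin{defn}
Let $F\subset X$ and $Q\in\D$. A finitely supported sequence $a$ is \emph{admissible} for $F$ in $Q$ if $I_Qa\ge1$ on $F\cap Q$. The infimum of $\|a\|^p$ over such sequences is denoted by $\kappa_Q(F)$. We also set
\[
\kappa_Q^+(F)=\sum_{R:\,\widehat R=Q}\kappa_R(F),\qquad
t_Q(F)=\biggl(\frac{\kappa_Q(F)}{c_Q}\biggr)^{1/(p-1)},\qquad
\tau_Q(F)=\sum_{Q'\sim Q}t_{Q'}(F).
\]
\end{defn}

These quantities increase with $F$, and $t_Q\le1$ and $\tau_Q\le C$. We omit $F$ when it is clear from the context.

\begin{lem}\label{l.rec}
For all $F$ and $Q$ we have $\kappa_Q=(1-t_Q)^{p-1}\kappa_Q^+$ and $t_Q\le1-c$. Consequently
\[
\kappa_Q\le\kappa_Q^+\le C\kappa_Q\qquad\text{and}\qquad\kappa_Q^+-\kappa_Q\simeq t_Q^p\,c_Q.
\]
\end{lem}

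\begin{proof}
A sequence with $a_Q=t<1$ is admissible in $Q$ exactly when $a/(1-t)$ is admissible in all children of $Q$. Thus
\[
\kappa_Q=\min_{0\le t\le1}\bigl(t^pc_Q+(1-t)^p\kappa_Q^+\bigr).
\]
The minimizer satisfies $t^{p-1}c_Q=(1-t)^{p-1}\kappa_Q^+$, and the minimum equals this common value. Hence the minimizer is $t_Q$, which gives the identity. Since $\kappa_Q^+\le Cc_Q$, we get $t_Q\le C(1-t_Q)$. Finally, $\kappa_Q^+-\kappa_Q=((1-t_Q)^{1-p}-1)\kappa_Q\simeq t_Q\kappa_Q=t_Q^pc_Q$.
\end{proof}

\begin{lem}\label{l.compare}
Let $F\subset\overline B(x,r)$ be compact and let $r/M\le\gamma^j\le Mr$. Then
\[
\capa(F,B(x,2r))\simeq\sum_{Q\in\D_j}\kappa_Q(F),
\]
with constants depending also on $M$.
\end{lem}

\begin{proof}
By Lemma~\ref{l.rec} we may change $j$ by a bounded amount. To bound the capacity from above, assume that $4\Lambda\gamma^j\le r$. Apply Lemma~\ref{l.up} to nearly optimal sequences in the cubes $Q\in\D_j$ that meet $F$. The maximum of the resulting functions is a test function for the capacity.

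For the converse, let $0\le u\le1$ be a test function. By reverse doubling we may assume that $\gamma^j/r$ is so large that $\mu(B(x,2r))\le\mu(Q)/2$ for all $Q\in\D_j$ meeting $F$. Then $u_Q\le\frac12$, and the sequence from Lemma~\ref{l.down}, restricted to the subcubes of $Q$, is admissible in $Q$.
\end{proof}

In particular, if $F$ is closed and $x\in Q$, then
\begin{align}
\Theta_F(x,r)&\le C\tau_Q(F)&&\text{for }\gamma\ell(Q)\le r\le\ell(Q),\label{e.th1}\\
\tau_Q(F)&\le C\Theta_F(x,r)&&\text{for }6\Lambda\ell(Q)\le r\le12\Lambda\ell(Q).\label{e.th2}
\end{align}
Indeed, in the first case $\overline B(x,r)$ is covered by the neighbors of $Q$, and in the second it contains them. Note that $\Theta_F$ is bounded.

By Lemma~\ref{l.rec}, the number $t_Q^pc_Q$ measures how much capacity is lost when the children of $Q$ are merged. Such losses telescope, and this yields the following key estimate.

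\begin{prop}\label{p.hardy}
Let $u\in\Lip_c(X)$ be equal to a constant $h$ on $F\subset X$. Then
\[
\sum_{Q:\,|u_Q-h|\ge1/2}\tau_Q(F)^p\,c_Q\le C\En(u).
\]
\end{prop}

\begin{proof}
Let $a$ be the sequence from Lemma~\ref{l.down}. The sum of $c_Q$ over the cubes with $a_Q\ge\frac12$ is at most $C\En(u)$, so these cubes are harmless. If $|u_Q-h|\ge\frac12$ and $a_Q<\frac12$, then all neighbors of $Q$ satisfy $|u_{Q'}-h|\ge\frac14$. Hence it suffices to bound $\sum_{Q\in\mathcal F}t_Q^pc_Q$ for an arbitrary finite family $\mathcal F$ of cubes with $|u_Q-h|\ge\frac14$ and $a_Q<\frac12$.

For $Q\in\mathcal F$, let $\mathcal F_Q$ consist of the maximal cubes of $\mathcal F$ strictly inside $Q$. Let $\mathcal G_Q$ consist of the cubes strictly inside $Q$ that are not contained in a member of $\mathcal F_Q$. Consider the sequence that equals $2a$ on $\mathcal G_Q$ and is a nearly optimal admissible sequence inside each member of $\mathcal F_Q$. On $F\cap Q$ we have $I_Qa-a_Q\ge\frac12$, so this sequence is admissible in every child of $Q$. Thus
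\[
\kappa_Q^+\le2^p\sum_{R\in\mathcal G_Q}a_R^pc_R+\sum_{R\in\mathcal F_Q}\kappa_R.
\]
The families $\mathcal G_Q$ are pairwise disjoint, and so are the families $\mathcal F_Q\subset\mathcal F$. Summation gives $\sum_{Q\in\mathcal F}(\kappa_Q^+-\kappa_Q)\le2^p\|a\|^p$, and Lemma~\ref{l.rec} completes the proof.
\end{proof}

Test functions will be built from admissible sequences that are much smaller than $t$.

\begin{lem}\label{l.flat}
Let $F\subset X$, $Q\in\D$, $L\ge1$, $\eps>0$ and $j\in\Z$. There is a sequence $a$, admissible for $F$ in $Q$ and supported on subcubes of $Q$ that meet $F$, such that $\|a\|^p\le C_L(\kappa_Q+\eps)$ and
\[
a_R\le t_R/L+\eps\qquad\text{for all $R$ of generation at most $j$}.
\]
\end{lem}

\begin{proof}
Take $J$ larger than $j$ and than the generation of $Q$. Define $\bar\kappa_R$ and $\bar t_R$ like $\kappa_R$ and $t_R$, but using only sequences supported in generations at most $J$. Then $\bar\kappa_R\to\kappa_R$ as $J\to\infty$. Lemma~\ref{l.rec} holds for $\bar\kappa_R$ in generations less than $J$. For $R\in\D_J$ we have $\bar t_R=1$ if $R$ meets $F$, and $\bar t_R=0$ otherwise.

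Let $H(R)=\sum_{R\subsetneq S\subset Q}\bar t_S$. Let $\mathcal G$ consist of the cubes $R\subset Q$ of generation less than $J$ with $H(R)<L$, and let $\mathcal A$ consist of those children of members of $\mathcal G$ that are not in $\mathcal G$. Then $\mathcal A$ is a partition of $Q$, and $H\le L+1$ on $\mathcal A$. Iterating Lemma~\ref{l.rec}, we obtain
\[
\bar\kappa_Q=\sum_{R\in\mathcal A}\bar\kappa_R\prod_{R\subsetneq S\subset Q}(1-\bar t_S)^{p-1}\ge e^{-CL}\sum_{R\in\mathcal A}\bar\kappa_R.
\]
Set $a_R=\bar t_R/L$ on $\mathcal G$, $a_R=\bar t_R$ on $\mathcal A\cap\D_J$, and $a_R=0$ elsewhere. Each $R\in\mathcal A$ has $H(R)\ge L$ or generation $J$, so $a$ is admissible. By Lemma~\ref{l.rec} and telescoping,
\[
\|a\|^p\le C\sum_{R\in\mathcal G}(\bar\kappa_R^+-\bar\kappa_R)+\sum_{R\in\mathcal A}\bar\kappa_R\le C\sum_{R\in\mathcal A}\bar\kappa_R\le Ce^{CL}\bar\kappa_Q.
\]
The claim follows when $J$ is large enough.
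\end{proof}

The last lemma of this section says that a Wiener sum which is bounded at one point is bounded on a set of substantial measure.

\begin{lem}\label{l.density}
For each $M\ge1$ there is $M'\ge1$ with the following property. If $\tau=\tau(F)$ and $I_Q\tau\le M$ at some point of $Q$, then $I_Q\tau\le M'$ on a subset of $Q$ of measure at least $\mu(Q)/M'$.
\end{lem}

\begin{proof}
Let $\eps>0$ be a small constant. Within $M/\eps$ generations below $Q$ there is a cube with $\tau\le\eps$. Since $\tau$ is bounded and $\mu$ is doubling, it suffices to show that $\tau_Q\le\eps$ implies $I_Q\tau\le C$ on half of $Q$.

Choose a sequence $a$ that is admissible in all neighbors of $Q$ and satisfies $\|a\|^p\le C\eps^{p-1}c_Q$. Write $m(R)=\sum_{S\subset R}a_S^pc_S$. Call a subcube $R$ of a neighbor of $Q$ heavy if
\[
m(R)>L\eps^{p-1}\ell(Q)^{-sp}\mu(R).
\]
The maximal heavy cubes have total measure at most $C\mu(Q)/L$. Fix $L$, independently of $\eps$, so that the balls $5B_R$ of these cubes cover at most half of $Q$. Let $x\in Q$ lie outside these balls, and let $x\in P\subset Q$ and $P'\sim P$.

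The cube $P'$ lies in a neighbor $Q'$ of $Q$. If $P'\subset S\subset Q'$, then $x\in5B_S$, and so $S$ is not heavy. This means that
\[
a_S^p\le m(S)/c_S\le L\eps^{p-1}(\ell(S)/\ell(Q))^{sp}.
\]
For small $\eps$ the sum of these $a_S$ is at most $\frac12$, and then $2a$ is admissible in $P'$. Hence
\[
t_{P'}^{p-1}\le2^pm(P')/c_{P'}\le C(\ell(P)/\ell(Q))^{sp}.
\]
Summing over $P'$ and $P$ gives $I_Q\tau(x)\le C$.
\end{proof}

\section{Boundedness results for truncated Riesz potentials}\label{s.riesz}

\emph{From now on $\Omega\subset X$ is an arbitrary open set, $E=X\setminus\Omega$ and $\tau=\tau(E)$. We fix $\lambda>0$, and constants may also depend on $\lambda$. They never depend on $\Omega$.}
\medskip

For $x\in\Omega$ we define the Wiener integral and the Wiener distance by
\[
W(x,r)=\int_0^r\Theta_E(x,t)\,\frac{dt}t,\qquad\varrho_\lambda(x)=\sup\{r>0:W(x,r)\le\lambda\}.
\]
The function $W(x,\cdot)$ is continuous and vanishes for $r\le\delta_E(x)$. Thus $r\le\varrho_\lambda(x)$ if and only if $W(x,r)\le\lambda$. By \eqref{e.th1} and \eqref{e.th2} there is a constant $C_0$, independent of $\lambda$, such that for $x\in\Omega\cap R$ and $R\subset Q$,
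\begin{gather}
W(x,\ell(Q))\le C_0I_Q\tau(x),\qquad
W(x,\ell(Q))-W(x,\ell(R))\le C_0\sum_{R\subsetneq S\subset Q}\tau_S,\label{e.W1}\\
I_Q\tau(x)\le C_0\bigl(1+W(x,\ell(Q))\bigr).\label{e.W2}
\end{gather}
The truncated Riesz potential and its dyadic version are defined for $x\in\Omega$ by
\[
\mathcal I_\lambda f(x)=\int_{0<d(x,y)<\varrho_\lambda(x)}\frac{f(y)\,d(x,y)^s}{\mu(B(x,d(x,y)))}\,d\mu(y),
\qquad
T_\lambda a(x)=\sum_{R\ni x,\ \ell(R)\le\varrho_\lambda(x)}a_R.
\]
The following is our main result. It contains Theorem~\ref{t.intro1}.

\begin{thm}\label{t.riesz}
Let $\sigma$ be a Borel measure on $\Omega$ and let $0<q<\infty$. Let $N,N_\lambda,N_\lambda'\in[0,\infty]$ be the best constants in the inequalities
\begin{align}
\|u\|_{L^q(\sigma)}&\le N\,\En(u)^{1/p}&&\text{for all }u\in\Lip_c(\Omega),\label{e.HS}\\
\|T_\lambda a\|_{L^q(\sigma)}&\le N_\lambda\|a\|&&\text{for all sequences }a,\notag\\
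\|\mathcal I_\lambda f\|_{L^q(\sigma)}&\le N'_\lambda\|f\|_{L^p(\mu)}&&\text{for all }f\ge0.\notag
\end{align}
Then $N\simeq N_\lambda\simeq N_\lambda'$.
\end{thm}

The equivalence $N\simeq N_\lambda$ comes from two pointwise statements.

\begin{thm}\label{t.point}
\leavevmode
\begin{itemize}
\item[(A)] For every $u\in\Lip_c(\Omega)$ there is a sequence $a$ such that $|u|\le T_\lambda a$ in $\Omega$ and $\|a\|^p\le C\En(u)$.
\item[(B)] For every finitely supported sequence $a$ and every compact $K\subset\Omega$ there is $u\in\Lip_c(\Omega)$ such that $u\ge T_\lambda a$ on $K$ and $\En(u)\le C\|a\|^p$.
\end{itemize}
\end{thm}

We will use that the truncation radius matters only up to a constant factor. Given a sequence $a$ and $M\ge1$, let $a'_R$ be the value of $a$ at the $k$th ancestor of $R$, where $\gamma^{-k}\ge M$. Then $a'$ is finitely supported if $a$ is, and
\begin{equation}\label{e.shift}
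\|a'\|\le C_M\|a\|,\qquad T_\lambda a'(x)\ge I_Qa(x)\quad\text{whenever }x\in Q\cap\Omega\text{ and }\ell(Q)\le M\varrho_\lambda(x).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t.point}(A)]
We first find a sequence $b'$ with $\|b'\|^p\le C\En(u)$ and $T_\lambda b'\ge1$ on $\{u\ge1\}$. Let $a$ be given by Lemma~\ref{l.down} and put
\[
b_Q=a_Q+C_0\lambda^{-1}\tau_Q\one_{\{u_Q\ge1/2\}}.
\]
Since $u=0$ on $E$, Proposition~\ref{p.hardy} gives $\|b\|^p\le C\En(u)$.

Let $u(x)\ge1$. The averages of $u$ over the cubes containing $x$ tend to $u(x)$ at small scales and to $0$ at large scales. Hence there is a smallest cube $Q\ni x$ with $u_Q<\frac12$, and it satisfies $I_Qb(x)\ge I_Qa(x)\ge1$. If $\ell(Q)>\varrho_\lambda(x)/\gamma$, consider instead the cube $P\ni x$ with $\varrho_\lambda(x)<\ell(P)\le\varrho_\lambda(x)/\gamma$. Then $P\subsetneq Q$, so $u_R\ge\frac12$ whenever $x\in R\subset P$. By \eqref{e.W1},
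\[
I_Pb(x)\ge C_0\lambda^{-1}I_P\tau(x)\ge\lambda^{-1}W(x,\ell(P))\ge1.
\]
In both cases \eqref{e.shift}, with $M=1/\gamma$, yields $T_\lambda b'(x)\ge1$.

Now apply this to each truncation $u^{[i]}$, and call the resulting sequence $b^i$. The sequence $\sup_i2^{i+2}b^i$ has the required properties, by \eqref{e.trunc}.
\end{proof}

Part (B) needs two lemmas. The first is a substitute for the Whitney decomposition. Its cubes are nested rather than disjoint, but the sets $Q^*$ attached to them have bounded overlap. We write $\lambda^*=(1+C_0)\lambda$ and
\[
Q^*=\{x\in Q\cap\Omega:\varrho_{\lambda^*}(x)\ge\ell(Q)\}.
\]
By \eqref{e.W2} we have $I_Q\tau\le C$ on $Q^*$.

\begin{lem}\label{l.blocks}
Fix $j_0\in\Z$ and consider only cubes of generation at least $j_0$. There is a family $\mathcal S\supset\D_{j_0}$ of cubes with the following properties, where $\pi(R)$ is the smallest member of $\mathcal S$ containing $R$.
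\begin{itemize}
\item[(A)] If $x\in R\cap\Omega$ and $\ell(R)\le\varrho_\lambda(x)$, then $x\in\pi(R)^*$.
\item[(B)] For every $M$, each point $x$ lies in at most $2+M/\lambda$ cubes $Q\in\mathcal S$ with $I_Q\tau(x)\le M$.
\end{itemize}
In particular, the sets $Q^*$, $Q\in\mathcal S$, have bounded overlap. If $a$ is supported in these generations and $a^Q$ is its restriction to $\{R:\pi(R)=Q\}$, then
\begin{equation}\label{e.blocks}
T_\lambda a\le C\sup_{Q\in\mathcal S}\one_{Q^*}I_Qa^Q,\qquad\sum_{Q\in\mathcal S}\|a^Q\|^p=\|a\|^p.
\end{equation}
\end{lem}

\begin{proof}
Let $H(R)$ be the sum of $\tau_S$ over the strict ancestors $S$ of $R$ of generation at least $j_0$. Call $\lfloor H(R)/\lambda\rfloor$ the level of $R$. Let $\mathcal S$ consist of $\D_{j_0}$ and of all cubes whose level exceeds that of their parent. Then $R$ and $\pi(R)$ have the same level, so
\[
\sum_{R\subsetneq S\subset\pi(R)}\tau_S=H(R)-H(\pi(R))<\lambda,
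\]
and (A) follows from \eqref{e.W1}. If $Q'\subsetneq Q$ are two cubes as in (B), then their levels are different, while $H(Q')-H(Q)\le I_Q\tau(x)\le M$. This proves (B). The remaining claims follow at once.
\end{proof}

The second lemma shows that, where the Wiener sum is bounded, vanishing on $E$ costs only a constant factor in energy.

\begin{lem}\label{l.local}
Let $Q\in\D$ and let $K\subset Q$ be a set with $\dist(K,E)>0$ and $I_Q\tau\le M$ on $K$. For every finitely supported sequence $a$ there is $0\le u\in\Lip_c(\Omega)$ with $u\ge I_Qa$ on $K$ and $\En(u)\le C_M\|a\|^p$.
\end{lem}

\begin{proof}
Let $V$ be a nonzero Lipschitz function with $0\le V\le\one_{2B_Q}$. We claim that there is $0\le v\in\Lip_c(\Omega)$ with $v\ge1$ on $K\cap\{V=1\}$ and $\En(v)\le C_M\En(V)$.

The compact set $F=E\cap\{V\ge\frac14\}$ is covered by the neighbors of $Q$, and $4V$ is a test function for $\capa(F,4B_Q)$. By Lemma~\ref{l.compare}, $\kappa_{Q'}(F)\le C\En(V)$ for all $Q'\sim Q$. Choose $j$ so that $2B_R\cap K=\emptyset$ for all cubes $R$ of generation greater than $j$ that meet $E$. In each neighbor of $Q$ apply Lemma~\ref{l.flat} to $F$, with $\eps\le\En(V)$, and then Lemma~\ref{l.up}. Let $\Phi\ge0$ be the sum of the resulting functions. Then
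\[
\Phi\ge1\text{ on }F,\qquad\En(\Phi)\le C_L\En(V).
\]
If $x\in2B_R$, then $R$ is a neighbor of the cube of the same generation that contains $x$. Since $t_R(F)\le t_R(E)$, we obtain for $x\in K$ that
\[
\Phi(x)\le CL^{-1}I_Q\tau(x)+C_{j,Q}\,\eps\le CM/L+C_{j,Q}\,\eps.
\]
Choose $L$ depending on $M$, and then $\eps$, so that $\Phi\le\frac14$ on $K$. Put $v=4(V-\Phi-\frac12)_+$. On $E$ we have $V-\Phi-\frac12\le-\frac14$, so $v$ vanishes near $E$. This proves the claim.

Now let $U\ge I_Qa$ be given by Lemma~\ref{l.up}. There are finitely many $i$ for which $I_Qa$ takes a value in $[2^{i+1},2^{i+2})$. For each of them, apply the claim to $V=U^{[i]}$ to get a function $v_i$. By \eqref{e.trunc}, $u=\max_i2^{i+2}v_i$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.point}(B)]
Choose $j_0$ so that \eqref{e.blocks} applies to $a$. For each of the finitely many $Q\in\mathcal S$ with $a^Q\ne0$, apply Lemma~\ref{l.local} to $a^Q$ and the set $K\cap Q^*$. A constant multiple of the maximum of the resulting functions is the desired $u$.
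\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.riesz}]
Theorem~\ref{t.point} and monotone convergence give $N\simeq N_\lambda$. This holds for every $\lambda>0$, and thus also $N\simeq N_{\lambda^*}$. It remains to prove that $N_\lambda\le CN_\lambda'$ and $N_\lambda'\le CN_{\lambda^*}$.

Given $a$, let $f=\sup_Ra_R\ell(R)^{-s}\one_{2B_R}$, so that $\|f\|_p\le C\|a\|$. By reverse doubling, there is $\eps>0$ such that $B(x,r)\setminus B(x,\eps r)$ always carries half of the measure of $B(x,r)$. If $x\in R$ and $r=\ell(R)\le\varrho_\lambda(x)$, then this annulus contributes at least $c\,a_R$ to $\mathcal I_\lambda f(x)$. The annuli have bounded overlap. Hence $T_\lambda a\le C\mathcal I_\lambda f$, and $N_\lambda\le CN'_\lambda$.

Conversely, let $0\le f\in L^p(\mu)$ and $G=\mathcal Mf$, and let $b$ and $a$ be the sequences of Lemma~\ref{l.stop}. If $x\in R$, then the annulus $\ell(R)\le d(x,y)<\ell(R)/\gamma$ contributes at most $Cb_R$ to $\mathcal I_\lambda f(x)$. Thus $\mathcal I_\lambda f\le CT_\lambda b$. By monotone convergence it suffices to estimate $T_\lambda b^0$, where $b^0$ is the restriction of $b$ to the generations at least $j_0$, uniformly in $j_0$.

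Take $\mathcal S$ from Lemma~\ref{l.blocks} and let $\mathcal S'=\{Q\in\mathcal S:Q^*\ne\emptyset\}$. Given $x\in\Omega$, let $R\ni x$ be the largest cube of generation at least $j_0$ with $\ell(R)\le\varrho_\lambda(x)$, and let $Q=\pi(R)$. Then $x\in Q^*$, and Lemma~\ref{l.stop} gives
\[
T_\lambda b^0(x)\le I_Qb(x)\le Cb_Q+I_Qa(x)\le T_{\lambda^*}(Cb\one_{\mathcal S'}+a)(x).
\]
By Lemma~\ref{l.density}, each $Q\in\mathcal S'$ has a subset $Z_Q$ with $\mu(Z_Q)\ge c\mu(Q)$ on which $I_Q\tau\le C$. By Lemma~\ref{l.blocks}(B) these sets have bounded overlap. Therefore
\[
\|b\one_{\mathcal S'}\|^p=\sum_{Q\in\mathcal S'}\mu(Q)\inf_QG^p\le C\sum_{Q\in\mathcal S'}\int_{Z_Q}G^p\,d\mu\le C\|f\|_p^p.
\]
Since also $\|a\|\le C\|f\|_p$, we conclude that $N'_\lambda\le CN_{\lambda^*}$.
\end{proof}

\begin{rem}
The proofs show that each $u\in\Lip_c(\Omega)$ satisfies $|u|\le\mathcal I_\lambda f\le C\varrho_\lambda^s\,\mathcal Mf$ for some $f$ with $\|f\|_p^p\le C\En(u)$. Hence
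\[
\int_\Omega|u|^p\varrho_\lambda^{-sp}\,d\mu\le C\En(u)
\]
in every open set. This is a capacitary Hardy inequality of the kind studied in \cite{CFX,Hara}. We make no attempt to find the sharp dependence on the threshold.
\end{rem}

\section{Two weight Hardy--Sobolev inequalities}\label{s.weights}

We write $\Omega_r=\{x\in\Omega:\varrho_\lambda(x)\ge r\}$ and let $\sigma_r$ be the restriction of $\sigma$ to $\Omega_r$. In this section constants may also depend on $q$.

\begin{thm}\label{t.weights}
Let $\sigma$ be a Borel measure on $\Omega$ and let $0<q<\infty$. The best constant $N$ in \eqref{e.HS} is comparable to the least $A\in[0,\infty]$ for which the following holds.
\begin{itemize}
\item[(A)] If $q>p$: for all $x\in X$ and $0<r_0\le r<\infty$,
\[
\sigma_r(B(x,r_0))^{1/q}\biggl(\int_{r_0/2}^{r}c(x,t)^{1-p'}\,\frac{dt}t\biggr)^{1/p'}\le A.
\]
\item[(B)] If $q=p$: for all $P\in\D$ and $r\ge\ell(P)$, the number $\sigma_r(P)$ is finite and
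\[
\sum_{R\subset P}c_R^{1-p'}\sigma_r(R)^{p'}\le A^{p'}\sigma_r(P).
\]
\item[(C)] If $q<p$: with $b_R=(\sigma_{\ell(R)}(R)/c_R)^{p'-1}$ and $k=q(p-1)/(p-q)$,
\[
\int_\Omega(T_\lambda b)^k\,d\sigma\le A^{pq/(p-q)}.
\]
\end{itemize}
If no such $A$ exists, then $N=\infty$.
\end{thm}

Suppose that $c(x,t)\ge c\,(t/r_0)^\eps c(x,r_0)$ for some $\eps>0$ and all $t\ge r_0$. Then the integral in (A) is comparable to $c(x,r_0)^{1-p'}$. Since $\sigma_r\le\sigma_{r_0}$, condition (A) reduces to
\begin{equation}\label{e.adams}
\sigma_r(B(x,r))\le C\,c(x,r)^{q/p}\qquad\text{for all }x\in X,\ r>0.
\end{equation}
Thus Theorem~\ref{t.intro2} is a special case. Within each cube of $\mathcal S$, the proof follows the known arguments for the whole space and for trees; compare \cite{ARS,COV}.

\begin{proof}
\emph{Necessity of \textup{(A)} and \textup{(B)}.}
Let $N<\infty$. Testing $T_\lambda$ on sequences with one nonzero term shows that $\sigma_{\ell(R)}(R)<\infty$ for all $R$. Hence each $\sigma_r$ is finite on bounded sets. Let $\nu$ be the restriction of $\sigma_r$ to a bounded Borel set. By H\"older's inequality and Theorem~\ref{t.riesz},
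\[
\sum_{\ell(R)\le r}a_R\nu(R)\le\int T_\lambda a\,d\nu\le CN\|a\|\,\nu(X)^{1/q'}
\]
for all $a$, and so by duality
\[
\sum_{\ell(R)\le r}c_R^{1-p'}\nu(R)^{p'}\le CN^{p'}\nu(X)^{p'/q'}.
\]
If the Borel set is the cube $P$, this is (B). Let it then be $B(x,r_0)$. In each generation with $\gamma r_0/2<\gamma^j\le r$, this ball meets boundedly many cubes, so the generation contributes at least $c\,\nu(X)^{p'}c(x,\gamma^j)^{1-p'}$ to the sum. This gives (A).

\emph{Sufficiency of \textup{(A)} and \textup{(B)}.}
We may assume that $A=1$. Fix a cube $Q$ and let $\omega$ be the restriction of $\sigma_{\ell(Q)}$ to $Q$. This is a finite measure. We claim that
\begin{equation}\label{e.weak}
\omega(\{I_Qa\ge1\})\le C\|a\|^q
\end{equation}
for all $a$. Let $\nu$ be the restriction of $\omega$ to $\{I_Qa\ge1\}$ and let $m=\nu(X)$. Then
\[
m\le\sum_{R\subset Q}a_R\nu(R)\le\|a\|\,Y^{1/p'},\qquad\text{where }Y=\sum_{R\subset Q}c_R^{1-p'}\nu(R)^{p'}.
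\]
It thus suffices to prove that $Y\le Cm^{p'/q'}$.

If $q=p$, then (B) says that the numbers $\alpha_R=c_R^{1-p'}\omega(R)^{p'}$ satisfy $\sum_{R\subset P}\alpha_R\le\omega(P)$ for all $P\subset Q$. The maximal cubes $P\subset Q$ with $\nu(P)>t\omega(P)$ have total $\omega$-measure at most $m/t$. Hence
\[
Y=\int_0^1p't^{p'-1}\sum_{R\subset Q:\ \nu(R)>t\omega(R)}\alpha_R\,dt\le\int_0^1p't^{p'-2}m\,dt=pm.
\]
If $q>p$, put $D(R)=\sum_{R\subset S\subset Q}c_S^{1-p'}$. Covering $R$ by boundedly many balls of radius $\ell(R)$ centered in $R$, we get from (A) that $\omega(R)\le CD(R)^{-q/p'}$. The numbers $c_R^{1-p'}$ are the increments of $D$ along a chain of cubes. Therefore, for each $x\in Q$,
\[
\sum_{x\in R\subset Q}c_R^{1-p'}\nu(R)^{p'-1}\le C\int_0^\infty\min\{m^{p'-1},t^{-q/p}\}\,dt\le Cm^{p'-1-p'/q}.
\]
Integration with respect to $\nu$ gives $Y\le Cm^{p'/q'}$, and \eqref{e.weak} follows.

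Now apply Lemma~\ref{l.blocks} with $\lambda'=\lambda/(1+C_0)$ in place of $\lambda$, so that $Q^*=Q\cap\Omega_{\ell(Q)}$. For finitely supported $a$, the estimates \eqref{e.blocks} and \eqref{e.weak} and the assumption $q\ge p$ give
\[
\sigma(\{T_{\lambda'}a>\tfrac12\})\le C\sum_{Q\in\mathcal S}\|a^Q\|^q\le C\|a\|^q.
\]
By monotone convergence this holds for all $a$. Theorem~\ref{t.point}(A), applied to the truncations of $u\in\Lip_c(\Omega)$, and \eqref{e.trunc} now yield
\[
\int_\Omega|u|^q\,d\sigma\le C\sum_i2^{iq}\sigma(\{u^{[i]}=1\})\le C\sum_i\bigl(2^{ip}\En(u^{[i]})\bigr)^{q/p}\le C\En(u)^{q/p}.
\]

\emph{Sufficiency of \textup{(C)}.}
If $A<\infty$, then all $b_R$ are finite. Cubes with $b_R=0$ affect $T_\lambda a$ only on a $\sigma$-null set, so we ignore them. We have
\[
T_\lambda a\le\bigl(T_\lambda(a^pb^{1-p})\bigr)^{1/p}(T_\lambda b)^{1/p'}
\qquad\text{and}\qquad\int_\Omega T_\lambda(a^pb^{1-p})\,d\sigma\le\|a\|^p.
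\]
H\"older's inequality with exponents $p/q$ and $p/(p-q)$ gives $N_\lambda\le A$.

\emph{Necessity of \textup{(C)}.}
Let $N<\infty$, fix $j_0\le j_1$, and take $\mathcal S$ from Lemma~\ref{l.blocks}. For $Q\in\mathcal S$, let $\omega_Q$ be the restriction of $\sigma$ to $Q^*$. It is finite since $N_{\lambda^*}<\infty$. For the cubes $R\subset Q$ of generation at most $j_1$ with $\omega_Q(R)>0$, set
\[
\beta^Q_R=\Bigl(\frac{\omega_Q(R)}{c_R}\Bigr)^{p'-1},\qquad V_R=\sum_{R\subset S\subset Q}\beta_S^Q,\qquad\alpha_R^Q=\beta_R^QV_R^{k/q-1}.
\]
Let $\alpha^Q$ and $\beta^Q$ vanish on all other cubes. For positive numbers $y_i$ and $h>0$, comparison with an integral shows that $\sum_iy_i(y_1+\dots+y_i)^{h-1}\simeq(\sum_iy_i)^h$, with constants depending on $h$. Since $p(k/q-1)=k-1$, we get
\[
I_Q\alpha^Q\simeq(I_Q\beta^Q)^{k/q},\qquad
\|\alpha^Q\|^p=\sum_R\omega_Q(R)\beta^Q_RV_R^{k-1}\simeq\int(I_Q\beta^Q)^k\,d\omega_Q=:Y_Q<\infty.
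\]
Let $Q$ run over a finite subfamily of $\mathcal S$, and put $a=\max_Q\alpha^Q$. Then $T_{\lambda^*}a\ge I_Q\alpha^Q$ on $Q^*$. As the sets $Q^*$ have bounded overlap,
\[
\sum_QY_Q\le C\int_\Omega(T_{\lambda^*}a)^q\,d\sigma\le CN^q\Bigl(\sum_QY_Q\Bigr)^{q/p}.
\]
Thus $\sum_{Q\in\mathcal S}Y_Q\le CN^{pq/(p-q)}$. By Lemma~\ref{l.blocks}(A), the part of $T_\lambda b$ coming from the generations between $j_0$ and $j_1$ is at most $\sum_{Q\in\mathcal S}\one_{Q^*}I_Q\beta^Q$. We use the bounded overlap once more and let $j_0\to-\infty$ and $j_1\to\infty$.
\end{proof}

The case $q=1$ is Wolff's inequality for an arbitrary open set.

\begin{cor}\label{c.wolff}
For every Borel measure $\sigma$ on $\Omega$,
\[
\sup\biggl\{\int_\Omega|u|\,d\sigma:u\in\Lip_c(\Omega),\ \En(u)\le1\biggr\}^{p'}\simeq\sum_{R\in\D}c_R^{1-p'}\sigma_{\ell(R)}(R)^{p'}.
\]
In particular, \eqref{e.green} holds.
\end{cor}

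\begin{proof}
Since $\int T_\lambda a\,d\sigma=\sum_Ra_R\sigma_{\ell(R)}(R)$, the right-hand side equals $N_\lambda^{p'}$ for $q=1$, and Theorem~\ref{t.riesz} applies.

Let now $X=\R^n$, $n\ge3$, $s=1$ and $p=2$. Then the left-hand side is the Green energy of $\sigma$. For every measure $\nu$, every $r=2^{-j}$ and $M\in\{1,2\}$ we have $\sum_{\ell(R)=r}\nu(R)^2\simeq(\nu\times\nu)(\{|x-y|<Mr\})$. Hence the right-hand side is comparable to $\iint k_M\,d\sigma\,d\sigma$, where $k_M(x,y)$ is the sum of $r^{2-n}$ over the dyadic $r$ with $|x-y|/M<r\le\min\{\varrho(x),\varrho(y)\}$. The kernel on the right-hand side of \eqref{e.green} lies between $ck_1$ and $Ck_2$.
\end{proof}

We now return to the distance weights of \cite{DILTV}. Here $\dima$ is the Assouad dimension.

\begin{cor}\label{c.distance}
Let $\emptyset\ne E\subset\R^n$ be closed and $\Omega=\R^n\setminus E$. Let $1<p<n$, $p<q\le np/(n-p)$ and $\beta>p-n$. Assume that either $\beta=0$ or
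\[
-(n-\dima(E))<\beta<(p-1)(n-\dima(E)).
\]
Put $\alpha=n-(q/p)(n-p+\beta)$, and define $\Omega_r$ using $s=1$ and $d\mu=\delta_E^\beta\,dx$. Then
\[
\biggl(\int_\Omega|u|^q\delta_E^{-\alpha}\,dx\biggr)^{1/q}\le C\biggl(\int_\Omega|\nabla u|^p\delta_E^\beta\,dx\biggr)^{1/p}
\]
holds for some $C$ and all $u\in C_0^\infty(\Omega)$ if and only if, for some $C'$,
\begin{equation}\label{e.aikawa}
\int_{B(x,3r)\cap\Omega_r}\delta_E^{-\alpha}\,dy\le C'r^{n-\alpha}\qquad\text{for all }x\in E,\ r>0.
\end{equation}
\end{cor}

\begin{proof}
If $\beta\ne0$, then $\dima(E)<n$, so $E$ is porous, and $\delta_E^\beta\in A_p$ by \cite[Theorem~1.1]{DILTV}. Thus (S1) and (S2) hold in all cases. By porosity and doubling, or trivially when $\beta=0$,
\[
c(x,r)\simeq r^{n-p}(\delta_E(x)+r)^\beta.
\]
Since $n-p>0$ and $n-p+\beta>0$, the inequality is equivalent to \eqref{e.adams} for $d\sigma=\delta_E^{-\alpha}\one_\Omega\,dx$. For $r\le\delta_E(x)/2$ this condition is automatic, because $q\le np/(n-p)$. For the other balls $c(x,r)^{q/p}\simeq r^{n-\alpha}$, and each of them lies in a ball $B(z,3r)$ with $z\in E$. Conversely, $B(z,3r)$ is covered by boundedly many balls of radius $r$ for which $c(x,r)^{q/p}\simeq r^{n-\alpha}$.
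\end{proof}

\begin{rem}
If $E$ has zero capacity, then $\Omega_r=\Omega$, and \eqref{e.aikawa} is the Aikawa condition behind the thin case in \cite{DILTV,LV}. If $E$ is uniformly fat, that is, $\Theta_E(x,r)\ge c$ for all $x\in E$ and $r>0$, then $\delta_E\ge cr$ on $\Omega_r$. In this thick case \eqref{e.aikawa} holds automatically. The two cases are thus the extremes of a single condition.
\end{rem}

\section{Capacities of condensers}\label{s.condenser}

We close with the general form of Theorem~\ref{t.intro3}. In this section $\lambda=1$.

\begin{thm}\label{t.condenser}
For every compact $K\subset\Omega$ we have $\capa(K,\Omega)\simeq\capa(K,X)+\mathcal J$, where
\[
\mathcal J=\int_0^\infty\!\!\int_X\min\{\Theta_K(x,r),\Theta_E(x,r)\}^p\,\frac{d\mu(x)\,dr}{r^{sp+1}}\,.
\]
\end{thm}

\begin{proof}
\emph{Lower bound.}
Clearly $\capa(K,X)\le\capa(K,\Omega)$. Let $0\le u\le1$ be a test function for $\capa(K,\Omega)$, so that $u=1$ on $K$ and $u=0$ on $E$. Every cube satisfies $|u_Q-1|\ge\frac12$ or $|u_Q|\ge\frac12$. By \eqref{e.th1} and two applications of Proposition~\ref{p.hardy},
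\[
\mathcal J\le C\sum_Q\min\{\tau_Q(K),\tau_Q(E)\}^pc_Q\le C\En(u).
\]

\emph{Upper bound.}
Fix a finite number $Y>\capa(K,X)+\mathcal J$, and work first in one of the adjacent dyadic systems. Let $\zeta_R=\min\{t_R(K),t_R(E)\}$. By \eqref{e.th2}, $\|\zeta\|^p\le CY$. Take a test function for $\capa(K,X)$ with energy less than $Y$. Its averages over all sufficiently large cubes are at most $\frac12$. By Lemma~\ref{l.down}, there is thus $j_0$ with
\[
\sum_{Q\in\D_{j_0}}\kappa_Q(K)\le CY.
\]

We now consider only cubes of generation at least $j_0$ that meet $K$. Call such a cube \emph{high} if $\kappa_R(K)\ge2\kappa_R(E)$, and \emph{low} if $\kappa_R(K)<\kappa_R(E)$. No cube is both. All sufficiently small cubes are high, because they miss $E$. Let $\mathcal L_0$ consist of the cubes of generation $j_0$. Inductively, let $\mathcal H_i$ consist of the maximal high cubes inside members of $\mathcal L_i$, and let $\mathcal L_{i+1}$ consist of the maximal low cubes inside members of $\mathcal H_i$. These families are finite and eventually empty. Write $h_i$ and $l_i$ for the sums of $\kappa_Q(K)$ over $\mathcal H_i$ and $\mathcal L_i$.

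If $\mathcal A$ is a finite family of disjoint subcubes of $Q$, then Lemma~\ref{l.rec} and telescoping give, for any set $F$,
\begin{equation}\label{e.tele}
\sum_{P\in\mathcal A}\kappa_P(F)\le\kappa_Q(F)+C\sum_Rt_R(F)^pc_R,
\end{equation}
where $R$ runs over the subcubes of $Q$ that strictly contain a member of $\mathcal A$. We apply this with $F=K$ in passing from $\mathcal L_i$ to $\mathcal H_i$. The cubes $R$ are then not high, so $t_R(K)\le C\zeta_R$. We apply it with $F=E$ in passing from $\mathcal H_i$ to $\mathcal L_{i+1}$. The cubes $R$ are then not low, so $t_R(E)=\zeta_R$. No cube $R$ is used twice. Therefore
\[
h_i\le l_i+\eps_i,\qquad
l_{i+1}\le\sum_{P\in\mathcal L_{i+1}}\kappa_P(E)\le\sum_{Q\in\mathcal H_i}\kappa_Q(E)+\eps_i'\le\tfrac12h_i+\eps_i',
\]
where $\sum_i(\eps_i+\eps'_i)\le C\|\zeta\|^p$. It follows that $\sum_ih_i\le CY$.

For each $Q\in\mathcal H=\bigcup_i\mathcal H_i$, choose a nearly optimal sequence $a^Q$ that is admissible for $K$ in $Q$. Let $\eta>0$ be a small constant, and put
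\[
a_R=\max_{Q\in\mathcal H}a^Q_R+\eta^{-1}\zeta_R\one_{\{\ell(R)\le\gamma^{j_0}\}}.
\]
Then $\|a\|^p\le C_\eta Y$. The sequence is finitely supported, since $\zeta_R=0$ unless $R$ meets both $K$ and $E$.

Let $x\in K$ and let $Q$ be the smallest member of $\mathcal H$ containing $x$. Then $I_Pa(x)\ge1$ for all $P\supset Q$. No cube with $x\in R\subset Q$ is low, since otherwise a smaller member of $\mathcal H$ would contain $x$. Thus $\zeta_R=t_R(E)$ for these cubes. We conclude that every cube $P\ni x$ satisfies
\begin{equation}\label{e.imply}
\sum_{x\in R\subset P}t_R(E)\ge\eta\quad\Longrightarrow\quad I_Pa(x)\ge1.
\end{equation}

Carry out this construction in each of the adjacent systems, and let $a'$ be given by \eqref{e.shift} with $M=\Lambda$. We claim that for every $x\in K$ we have $T_1a'(x)\ge1$ in at least one system. This is clear if $\varrho_1(x)=\infty$. Otherwise $W(x,\varrho_1(x))=1$. Each ball $\overline B(x,r)$ lies in a cube $R$ of some system with $r\le\ell(R)\le\Lambda r$, and then $\Theta_E(x,r)\le Ct_R(E)$ by Lemma~\ref{l.compare}. Hence
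\[
1=W(x,\varrho_1(x))\le C\sum_{\text{systems}}\ \sum_{R\ni x,\ \ell(R)\le\Lambda\varrho_1(x)}t_R(E).
\]
If $\eta$ is small enough, one of the inner sums is at least $\eta$, and the claim follows from \eqref{e.imply} and \eqref{e.shift}.

Finally, apply Theorem~\ref{t.point}(B) to $a'$ in each system, and let $u$ be the maximum of the resulting functions. Then $u\in\Lip_c(\Omega)$, $u\ge1$ on $K$ and $\En(u)\le CY$.
\end{proof}

\begin{rem}
Neither term in Theorem~\ref{t.condenser} can be omitted. If $E$ has zero capacity, then $\mathcal J=0$. On the other hand, let $s=1$ and $p=n\ge2$ in $\R^n$, and take $K=\overline B(0,1)$ and $\Omega=B(0,R)$ with $R$ large. Then $\capa(K,\R^n)=0$. Only balls of radius at least $R/3$ meet both plates, and $\Theta_K(x,r)\simeq1/\log r$ for $|x|\le r/2$. Hence
\[
\mathcal J\simeq\int_R^\infty(\log r)^{-n}\,\frac{dr}r\simeq(\log R)^{1-n},
\]
in agreement with the classical value of the conformal capacity of a ring.
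\end{rem}

\end{document}
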